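\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
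\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\bH}{\mathbf H}

\title[Okamoto--Painlev\'e pairs in every dimension]{Compactification of moduli spaces of irregular connections and Okamoto--Painlev\'e pairs in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compactify the moduli spaces of stable meromorphic connections of coprime rank and degree, on a curve of any genus and with arbitrary formal types. First, we construct a smooth Poisson orbifold compactification with normal crossing boundary. In rank two we obtain a smooth projective variety. Second, we construct a minimal compactification, unique up to isomorphism in codimension one. It is a terminal Poisson variety whose boundary is the support of an anticanonical divisor, and in dimension two it is the Okamoto--Painlev\'e pair. Finally, we show that Schlesinger transformations and middle convolutions are isomorphisms in codimension one between these varieties. As a consequence, all discrete Schlesinger systems on these moduli spaces have at most quadratic degree growth.
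\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the boundary of the moduli spaces of irregular connections. Let $C$ be a smooth projective curve over $\CC$ with marked points $t_1,\dots,t_\nu$, $\nu\ge1$, and let $r\ge 1$ and $d$ be coprime integers. At each marked point we fix a formal type and exponents. They are arbitrary: ramification, multiplicities and resonance are allowed. Let $M$ be the moduli space of stable parabolic connections of rank $r$ and degree $d$ with these data (Definition \ref{def:par}). It is a smooth quasi-projective variety with a symplectic form $\omega$. We assume that it is nonempty, of dimension $2n>0$. If it is disconnected, we treat each component separately.

These varieties include the phase spaces of the Painlev\'e equations, of the Garnier systems and their degenerations, and of the Jimbo--Miwa--Ueno equations. For these equations with generic exponents, coprimality is no restriction, because a Schlesinger transformation changes $d$ by one.

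\subsection{When the moduli space is a surface}

Okamoto \cite{Oka} compactified the phase space of each Painlev\'e equation to a smooth projective surface $X$. Its boundary is the support of an effective divisor $Y=\sum m_iY_i$ such that
\begin{equation}\label{eq:OP}
Y\in|-K_X|,\qquad Y\cdot Y_i=0\quad\text{for all }i.
\end{equation}
Such a pair $(X,Y)$ is called an \emph{Okamoto--Painlev\'e pair} \cite{STT}. It is determined by its open part, and B\"acklund transformations extend to it. These facts are the basis of the geometric theory of the differential and discrete Painlev\'e equations \cite{Sak,STT}.

Inaba, Iwasaki and Saito \cite{IIS} obtained the pair of $P_{VI}$ from the moduli problem. For the unramified irregular Painlev\'e cases Miyazaki used refined parabolic structures (see \cite[Section 1]{KLS}). Komyo, Loray and Saito \cite{KLS} then used these structures to compactify the moduli spaces of the underlying rank two parabolic bundles on $\PP^1$, for any polar divisor. Inaba and Komyo \cite{IK} recently constructed quasi-projective moduli spaces of $\lambda$-connections of generic ramified type. Their stated aim is a modular compactification in the irregular Painlev\'e cases.

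Less is known in higher dimension. Carstea and Takenawa \cite{CT,Tak} resolved the B\"acklund transformations of several four-dimensional systems by explicit blow-ups. Projective compactifications by $\phi$-connections \cite{IIS} or by sheaves on noncommutative surfaces \cite{Rai} exist more generally, but their singularities are not controlled. For regular singularities, Simpson's quotient of the space of $\lambda$-connections \cite{Sim2,dCZ} is an orbifold. For irregular singularities this construction breaks down. When a connection is rescaled, the eigenvalues of its polar part collide, and its parabolic structure need not have a limit. This is the loss of compactness studied in \cite{KLS}.

\subsection{Results}

First we construct an orbifold compactification. Its points are $\lambda$-connections with a refined parabolic structure (Definition \ref{def:ref}), up to scaling.

\begin{thmA}[Section \ref{sec:orb}]\label{thm:A}
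The variety $M$ is the complement of a simple normal crossing divisor in a smooth proper Deligne--Mumford stack with projective coarse space and with cyclic stabilizers of order at most $r$. The Poisson bivector $\omega^{-1}$ extends to this stack and vanishes on the boundary.

If $r=2$, then $M$ is also the complement of a simple normal crossing divisor in a smooth projective variety, to which $\omega^{-1}$ extends, and $\omega^n$ has a pole along every boundary component.
\end{thmA}

Second we single out a distinguished compactification. For a divisorial valuation $v$ of $\CC(M)$, let $\bH(v)\in\QQ_{\ge0}$ be the order of the pole of the universal connection along $v$, computed in the best meromorphic gauge (Definition \ref{def:H}).

\begin{definition}
A \emph{minimal compactification} of $M$ is a projective variety $X$ with terminal singularities which contains $M$ as a dense open subset and carries a $\QQ$-Cartier $\QQ$-divisor $H$ such that
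\begin{itemize}
\item $v(H)=\bH(v)$ for every divisorial valuation $v$;
\item $K_X+NH$ is nef for all $N\gg0$.
\end{itemize}
\end{definition}

The definition does not mention $\omega$. Nevertheless these varieties have the properties of Okamoto's surfaces.

\begin{thmA}[Section \ref{sec:min}]\label{thm:B}
\leavevmode
\begin{itemize}
\item[(i)] A minimal compactification $X$ of $M$ exists. It can be chosen in a projective family over the space of all exponents, and this family is analytically a product near each of its points.
\item[(ii)] For every minimal compactification, $\omega^{-1}$ extends to a Poisson structure on $X$. The polar divisor $Y=\sum m_iY_i$ of $\omega^n$ belongs to $|-K_X|$, and $\Supp Y=\Supp H=X\setminus M$.
\item[(iii)] The divisor $H$ is nef of numerical dimension $n$. For every ample divisor $A$,
\[
Y\cdot Y_i\cdot H^{n-1}\cdot A^{n-1}=0\quad\text{for all }i.
\]
\item[(iv)] The variety $X$ is unique up to isomorphism in codimension one. More generally, every B\"acklund map $M\dashrightarrow M'$ is an isomorphism in codimension one between minimal compactifications.
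\item[(v)] If $n=1$, then $(X,Y)$ is an Okamoto--Painlev\'e pair, and $X$ is the only compactification of $M$ that underlies such a pair.
\end{itemize}
\end{thmA}

B\"acklund maps (Definition \ref{def:Back}) include Schlesinger transformations and middle convolutions. By (v), the construction recovers the surfaces of Okamoto and Sakai in all Painlev\'e cases, ramified or not.

Third we apply this to the discrete dynamics.

\begin{corA}[Section \ref{sec:deg}]\label{cor:C}
For any genus and any formal types, let $\tau$ be a Schlesinger transformation which preserves $d$, and regard the exponents as variables. Then the degree of $\tau^j$ is $O(j^2)$.
\end{corA}

\begin{remark}
The space of refined parabolic structures is obtained by resolution of singularities, so the orbifold in Theorem \ref{thm:A} is not explicit in general. For $n>1$ we do not claim that $X$ is smooth, that it represents a moduli problem, or that $-K_X$ is nef.
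\end{remark}

\begin{remark}
The existence of minimal models of generalized pairs is announced in \cite{OAI}. Given the nef divisor $H$ constructed here, that result would produce a single minimal model. It gives neither the family in (i) nor the statements (ii) and (iii), and we do not use it. We show instead that every step of the minimal model program persists along the deformation from connections to Higgs bundles, where the Hitchin map forces termination.
\end{remark}

The paper is organized as follows. In Section \ref{sec:formal} we encode any formal type by a subgroup of $\mathrm{GL}_r(\cO_D)$ and a character. In Section \ref{sec:ref} we define refined parabolic structures and construct a smooth Poisson local model. Theorem \ref{thm:A} is proved in Section \ref{sec:orb}, Theorem \ref{thm:B} in Section \ref{sec:min}, and Corollary \ref{cor:C} in Section \ref{sec:deg}.

\section{Parabolic connections}\label{sec:formal}

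\subsection{Formal types}

Let $z$ be a local coordinate at a marked point. A \emph{formal type} is a finite family of triples $(e_\alpha,q_\alpha,(r_{\alpha,k})_k)$ of the following kind. Put $w_\alpha=z^{1/e_\alpha}$. The element $q_\alpha\in w_\alpha^{-1}\CC[w_\alpha^{-1}]$ generates $\CC((w_\alpha))$ over $\CC((z))$, and no two $q_\alpha$ are Galois conjugate. The $r_{\alpha,k}$ are positive integers with sum $r_\alpha$, and $\sum e_\alpha r_\alpha=r$.

\begin{definition}\label{def:par}
Let $(E,\nabla)$ be a vector bundle with a meromorphic connection. A \emph{parabolic structure} of the given type with \emph{exponents} $\rho_{\alpha,k}\in\CC$ consists of a decomposition $E\otimes\CC[[z]]=\bigoplus\hat E_\alpha$, a structure of free $\CC[[w_\alpha]]$-module of rank $r_\alpha$ on each $\hat E_\alpha$, and a flag of type $(r_{\alpha,k})_k$ in each $\hat E_\alpha/w_\alpha\hat E_\alpha$. We require
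\[
\nabla=\bigoplus_\alpha\Big(\nabla_\alpha+q_\alpha\frac{dz}z\Big),
\]
where $\nabla_\alpha$ is a logarithmic connection over $\CC[[w_\alpha]]$ whose residue preserves the flag and acts on its $k$-th graded piece by the scalar $\rho_{\alpha,k}-(e_\alpha-1)/2$.

A \emph{parabolic connection} is a connection which has a parabolic structure at each marked point and is regular elsewhere. It is \emph{stable} if every nonzero proper $\nabla$-invariant subbundle has slope less than $d/r$.
\end{definition}

By the Hukuhara--Levelt--Turrittin theorem, every meromorphic connection has a lattice with such a structure. For generic unramified types we recover the connections of \cite{IS,KLS}. We write $a$ for a triple $(t_i,\alpha,k)$. The Fuchs relation is $d+\sum_ar_a\rho_a=0$.

\subsection{A polarization}

The following construction is modelled on the groups of Howe and Yu in the representation theory of $p$-adic groups \cite{Yu}. We work at one marked point. Put
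\[
V=\bigoplus_\alpha\CC((w_\alpha))^{r_\alpha},\qquad \fa=\End_{\CC((z))}(V).
\]
These are completed graded spaces with $\deg w_\alpha=1/e_\alpha$, and subscripts denote degrees. Let $\delta$ be the grading operator of $V$. The form $\langle x,y\rangle=\Res\tr(xy)\,dz/z$ puts $\fa_s$ and $\fa_{-s}$ in duality.

Write $Q=\bigoplus q_\alpha=Q_1+\dots+Q_m$, where $Q_j$ is homogeneous of degree $-k_j$ and $k_1>\dots>k_m>0$. The $Q_j$ are semisimple and commute. Let $\fa^j$ be the centralizer of $Q_1,\dots,Q_j$, and put $\fm^j=[Q_j,\fa^{j-1}]$. Then $\fa^{j-1}=\fa^j\oplus\fm^j$ is an orthogonal decomposition into graded $\fa^j$-bimodules, and $\mathrm{ad}\,Q_j$ is bijective on $\fm^j$. The last centralizer is $\fc=\fa^m=\prod M_{r_\alpha}(\CC((w_\alpha)))$. Let $\fb\subset\fc_0$ be the stabilizer of the standard flags.

The form $\langle[Q_j,x],y\rangle$ is symplectic on $\fm^j_{k_j/2}$. As a $\fc_0$-bimodule this space has the form $\bigoplus U_{\alpha\beta}\otimes\mathrm{Hom}(\CC^{r_\beta},\CC^{r_\alpha})$. The symplectic form comes from perfect pairings between $U_{\alpha\beta}$ and $U_{\beta\alpha}$, which are alternating for $\alpha=\beta$. Take the summands with $\alpha<\beta$ and a Lagrangian subspace of each $U_{\alpha\alpha}$. This gives a Lagrangian sub-bimodule $\fv^j$. Put
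\[
\fu^j=\fv^j\oplus\fm^j_{>k_j/2},\qquad \fu=\fc_{>0}\oplus\bigoplus_j\fu^j,\qquad\fp=\fb\oplus\fu .
\]
For $i<j$ the products $\fu^i\fu^j$ and $\fu^j\fu^i$ lie in $\fm^i_{>k_i/2}$, and $\fu^j\fu^j\subset\fa^{j-1}_{\ge k_j}\subset\fu$. So $\fp$ is an associative subalgebra of $\fa_{\ge0}\subset\End(V_{\ge0})$, and $\fu$ is an ideal of it. Comparing degrees, and using that $\fv^j$ is Lagrangian, we find
\begin{equation}\label{eq:perp}
\langle Q,[\fp,\fp]\rangle=0,\qquad \fu^\perp=\fc_{\ge0}\oplus\bigoplus_j[Q_j,\fu^j].
\end{equation}

\begin{lem}\label{lem:nf}
Let $\hbar\in\{0,1\}$. Call an operator $\hbar\delta+\xi$ \emph{normal} if $\xi\in Q+\fc_{\ge0}$. The following hold with coefficients in any $\CC$-algebra.
\begin{itemize}
\item[(a)] Every $\hbar\delta+\xi$ with $\xi\in Q+\fu^\perp$ is conjugate under $1+\fu$ to a normal operator.
\item[(b)] An element $g\in\fa$ which intertwines two normal operators lies in $\fc$.
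\end{itemize}
\end{lem}

\begin{proof}
(a) By \eqref{eq:perp} and the inclusion $\fa_{>0}\subset\fu^\perp$, the group $1+\fu$ preserves $\hbar\delta+Q+\fu^\perp$. Suppose that $\xi\in\fa^{j-1}$. Then $\xi-Q_1-\dots-Q_j$ has degree $>-k_j$, and $Q_1,\dots,Q_{j-1}$ are central in $\fa^{j-1}$. The lowest term of the $\fm^j$-component of $\xi$ is $[Q_j,x]$ with $x\in\fu^j$ homogeneous. Conjugation by $1+x$ removes it and otherwise changes only terms of higher degree. This process converges and gives $\xi\in\fa^j$. We conclude by induction on $j$.

(b) Suppose that $g\in\fa^{j-1}$. Its $\fm^j$-component is again an intertwiner. The lowest term of this component commutes with $Q_j$, so the component is zero. Thus $g\in\fa^j$.
\end{proof}

Now we take all marked points together. Choose an effective divisor $D$ with support $\{t_1,\dots,t_\nu\}$, so large that at each point the endomorphisms of $V_{\ge0}$ vanishing along $D$ lie in $\fp$ and are orthogonal to $Q$. Put $G=\mathrm{GL}_r(\cO_D)$. Let $P\subset G$ be the image of the product of the unit groups $\fp^\times$, and write $\fp$ also for its Lie algebra. The group $P$ is connected and contains the scalars. The determinants on the graded pieces of the flags define a surjection $P\to T$ onto a torus, and we regard $\rho$ as an element of $\ft^*\subset\fp^*$. Let $\chi\in\fp^*$ be the sum of the forms $\langle Q,\cdot\rangle$. It vanishes on $[\fp,\fp]$ and on each $\fb$, so it is the differential of a homomorphism $P\to\mathbb G_a$.

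The residue pairing identifies $\fg^*$ with the space of polar parts along $D$. For a connection with poles bounded by $D$, a frame of $E|_D$ therefore gives an element $\nabla|_D\in\fg^*$. A change of frame acts on it by the coadjoint action.

\begin{prop}\label{prop:red}
Parabolic structures with exponents $\rho$ on $(E,\nabla)$ correspond bijectively, also in families, to reductions to $P$ of the frame bundle of $E|_D$ for which $\nabla|_D$ restricts to $\chi+\rho$ on $\fp$.
\end{prop}

\begin{proof}
Choose a formal frame $E\otimes\CC[[z]]\cong V_{\ge0}$ and write $\nabla_{z\partial_z}=\delta+\xi$. In the monomial basis we have $\delta=z\partial_z+\theta$ with $\theta\in\fa_0$. For $x=(x_\alpha)\in\fb$ we have $\langle\theta,x\rangle=\sum\frac{e_\alpha-1}2\tr x_\alpha$. So the condition on $\nabla|_D$ reads $\xi\in Q+\Lambda+\fp^\perp$, where $\Lambda\in\fc_0$ is the block scalar matrix with entries $(\rho_{\alpha,k}-\frac{e_\alpha-1}2)/e_\alpha$. The frames which satisfy this condition and make $\delta+\xi$ normal are exactly the frames adapted to parabolic structures. By Lemma \ref{lem:nf}(a), each reduction contains such a frame. By (b), any two such frames in one reduction differ by a unit of $\fp\cap\fc$, so they define the same parabolic structure.
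\end{proof}

\begin{prop}\label{prop:proper}
The moment map $G\times^P(\chi+\fp^\perp)\to\fg^*$ is proper.
\end{prop}

\begin{proof}
We work at one marked point and use the valuative criterion with $R=\CC[[t]]$ and $F=\CC((t))$. After lifting from $\cO_D$ to formal series, we are given $g\in\mathrm{GL}(V_{\ge0})(F)$ and $\xi\in(Q+\fp^\perp)(F)$ such that $\eta=g\xi g^{-1}$ has coefficients in $R$. We may multiply $g$ on the left by $R$-points and on the right by $\fp^\times(F)$, and we must reach $g=1$.

The quotient $\mathrm{GL}(V_{\ge0})/\fa_{\ge0}^\times$ is a flag variety, so we may assume $g\in\fa^\times_{\ge0}(F)$. By Lemma \ref{lem:nf}(a) we may assume $\xi\in Q+\fc_{\ge0}$. Suppose that $g\in\fa^{j-1}$, and let $g_0$ be its term of degree zero. The lowest term of $\eta-Q_1-\dots-Q_{j-1}$ is $g_0Q_jg_0^{-1}$, which therefore has coefficients in $R$.

The orbit of $Q_j$ under $(\fa_0^{j-1})^\times$ is closed. Indeed, after setting $z=1$, it is the orbit of a homogeneous semisimple element of a cyclically graded reductive Lie algebra under the group of degree zero, and such orbits are closed \cite{Vin}. So after a left multiplication $g_0$ commutes with $Q_j$. The process in the proof of Lemma \ref{lem:nf}(a), carried out with $R$-points of $1+\fa^{j-1}_{>0}$, now makes $\eta\in\fa^j$. The argument of (b) then gives $g\in\fa^j$.

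By induction we reach $g\in\fc^\times_{\ge0}(F)$. This finishes the proof, since $\fc^\times_{\ge0}/(\fp\cap\fc)^\times$ is a flag variety.
\end{proof}

\section{Refined parabolic structures}\label{sec:ref}

\subsection{Definition}

Put $J=G/P$. For $\ell\in J$ let $\fp_\ell$ be the Lie algebra of its stabilizer. Both $\chi$ and the elements of $\ft^*$ define characters of $\fp_\ell$. Consider the two equivariant subbundles
\[
\{(\ell,\xi,\sigma,\epsilon):\ \xi|_{\fp_\ell}=\sigma+\epsilon\chi\}\ \supset\ \{(\ell,\xi,\sigma,0):\ \xi|_{\fp_\ell}=\sigma\}
\]
of $J\times(\fg^*\oplus\ft^*\oplus\CC)$. They define maps from $J$ to two Grassmannians. Take an equivariant projective completion of $J$, the closure of the graph of these maps, and an equivariant resolution. We obtain a smooth projective $G$-variety $\bar J\supset J$ with simple normal crossing boundary, over which the two bundles extend to subbundles $Z\supset Z_0$. We fix such a $\bar J$.

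\begin{definition}\label{def:ref}
A \emph{refined parabolic structure} on a bundle $E$ is a point of the twist of $\bar J$ by the $G$-torsor of frames of $E|_D$.
\end{definition}

The name is taken from \cite{KLS}, where chains of submodules compactify the space of free lines in $\cO_D^2$. Here we also need the subbundles to extend. This is a form of the Nash blow-up of a singular foliation; see \cite{LLR}.

\begin{example}
Let $r=2$ and $Q=\mathrm{diag}(a,-a)/z$ with $a\ne0$. Then $J$ is the quadric $\{x\in\mathfrak{sl}_2:\det x=-a^2\}$, and we may take its closure $\bar J=\{[x:y]:\det x=-a^2y^2\}$. Write a polar part as $(\xi_0/z+\xi_1)\,dz/z$. Then $Z$ is given by
\[
(\xi_0,\epsilon)\in\CC(x,y),\qquad\tr\xi_1=\sigma_1+\sigma_2,\qquad\tr(x\xi_1)=ay(\sigma_1-\sigma_2).
\]
The divisor $\epsilon=0$ has two components. The leading term $\xi_0$ is zero on one and nilpotent on the other.
\end{example}

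\subsection{The local model}

Embed $P$ in $G\times T$ by $p\mapsto(p,\bar p^{-1})$, where $\bar p$ is the image of $p$ in $T$. The principal $T$-bundle $(G\times T)/P\to J$ extends to a principal $T$-bundle $\tilde J\to\bar J$, because line bundles on $J$ extend. The action of $G$ extends too. Indeed, for each of these line bundles the action is a rational isomorphism of line bundles on $G\times\bar J$. Its divisor is pulled back from $\bar J$, and it is zero on $\{1\}\times\bar J$. Let $\tilde Z\supset\tilde Z_0$ be the pull-backs of $Z\supset Z_0$ to $\tilde J$. Put
\[
Z'=\{(\ell,\xi,\rho,\epsilon)\in\bar J\times\fg^*\times\ft^*\times\CC:\ (\ell,\xi,\epsilon\rho,\epsilon)\in Z\}.
\]

\begin{prop}\label{prop:local}
\leavevmode
\begin{itemize}
\item[(i)] The smooth variety $\tilde Z$ has a Poisson structure, of weight $-1$ for the scaling of the fibres. The function $\epsilon$ is a Casimir, and $G\times T$ acts with moment map $(\xi,\sigma)$.
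\item[(ii)] The scheme $Z'$ is a vector bundle over $\bar J\times\ft^*$. The support of the divisor $\epsilon=0$ has simple normal crossings relative to $\ft^*$. If $\epsilon\ne0$, then $\ell\in J$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Give $\tilde J\times(\fg\oplus\ft)^*\times\CC$ the Poisson structure with
\[
\{x,y\}=[x,y],\qquad\{x,f\}=x\cdot f,\qquad\{f,f'\}=0\qquad(x,y\in\fg\oplus\ft,\ f,f'\in\cO_{\tilde J})
\]
and with $\epsilon$ a Casimir. Over $J$ and for fixed $\epsilon$, this is $T^*(G\times T)/P$. The corresponding part of $\tilde Z$ is the symplectic leaf obtained by reduction at the character $\epsilon\chi$. The closure of a Poisson subvariety is a Poisson subvariety. Hence $\tilde Z$ and $\tilde Z_0$ are Poisson subvarieties, and (i) follows.

(ii) The torus $T$ acts freely on $\tilde Z_0$, so its moment map $\sigma$ is a submersion. It is linear on the fibres. Its differential along the zero section shows that $\sigma\colon Z_0\to\ft^*$ is surjective on every fibre. Hence $Z'=\ker(\sigma-\epsilon\rho\colon Z\to\ft^*)$ is a vector bundle, and $Z'\cap Z_0$ is a subbundle with quotient $Z/Z_0$.

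The linear form $\epsilon$ factors through the line bundle $Z/Z_0$, so it is given by a section $e$ of $(Z/Z_0)^*$ on $\bar J$. Thus $\{\epsilon=0\}$ is the union of $Z'\cap Z_0$ and the preimage of $\{e=0\}$. It remains to prove that $\{e\ne0\}=J$. The locus $\{\rho=0,\ \epsilon=1\}$ is an affine bundle over $\{e\neq0\}$, so it is irreducible. Its part over $J$ is open. By Proposition \ref{prop:proper} this part is proper over $\fg^*$, hence also closed. So it is the whole locus.
\end{proof}

\section{The orbifold compactification}\label{sec:orb}

\subsection{The moduli space and its Poisson structure}

A $\lambda$-connection satisfies $\nabla(fs)=f\nabla s+\lambda s\otimes df$. We use two known results.

\smallskip
(F1) Stable $\lambda$-connections of rank $r$ and degree $d$, with poles bounded by $D$ and with $\lambda\in\CC$ variable, have a quasi-projective moduli space $\cN$. It carries an ample determinant line bundle $\Theta$ \cite[Theorem 4.7]{Sim1}. As $r$ and $d$ are coprime, semistable objects are stable and there is a universal family. A family over a discrete valuation ring with stable generic fibre can be modified along the special fibre so that this fibre becomes stable \cite[Section 5]{Lan}.

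\smallskip
(F2) Let $D'>0$ be a divisor. Let $\mathcal B$ be the smooth algebraic space of bundles $E$ with $H^0(\End E(-D'))=0$, together with a frame of $E|_{D'}$. Let $\hat{\mathcal B}\to\mathcal B$ be the $\Gm$-bundle of $\det R\Gamma(E\otimes K_C^{1/2})$. Then the fibre of $T^*\hat{\mathcal B}$ is canonically the space of pairs $(\lambda,\nabla)$, where $\nabla$ is a $\lambda$-connection on $E$ with poles bounded by $D'$. With suitable signs, the moment map of $\mathrm{GL}_r(\cO_{D'})\times\Gm$ is $(\nabla|_{D'},\lambda)$.

This is the Serre dual of the description of the Atiyah algebra of the determinant line in \cite[Section 2]{BS}. Namely, the tangent space of $\hat{\mathcal B}$ is $H^1$ of the preimage of $\End E(-D')$ in the dual of the Atiyah bundle of $E$. See also \cite{BF,BH}. The form $\omega$ is obtained from $T^*\hat{\mathcal B}$ by the reduction below.

\smallskip
Define the vector space
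\[
S=\Big\{s=(\hbar,\rho)\in\CC\oplus\ft^*:\ \hbar d+\sum r_a\rho_a=0\Big\}.
\]
Let $\cU$ be the moduli space of tuples $(s,\epsilon,E,\nabla,\ell)$ of the following kind. We have $s=(\hbar,\rho)\in S$ and $\epsilon\in\CC$. The pair $(E,\nabla)\in\cN$ is an $\epsilon\hbar$-connection, and $\ell$ is a refined parabolic structure on $E$. In one, hence any, frame of $E|_D$ we require
\[
(\ell,\nabla|_D,\rho,\epsilon)\in Z'.
\]
The space $\cU$ is projective over $\cN\times S\times\CC$. The group $\Gm$ acts on it by scaling $(\epsilon,\nabla)$. Let $\cM\subset\cU$ be the locus $\epsilon=1$, with fibres $M_s$ over $S$. By Propositions \ref{prop:red} and \ref{prop:local}(ii), we have $M=M_{(1,\rho)}$. The fibre $M_0$ is a moduli space of irregular Higgs bundles.

\begin{prop}\label{prop:U}
\leavevmode
\begin{itemize}
\item[(i)] The map $\cU\to S$ is smooth, and the support of $\{\epsilon=0\}$ has simple normal crossings relative to $S$.
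\item[(ii)] There is a Poisson bivector $\pi$ on $\cU$, of weight $-1$, for which $\epsilon$ and the functions on $S$ are Casimirs. It is nondegenerate on each $M_s$.
\item[(iii)] There are a torus $\mathbb T$ with $\mathrm{Lie}(\mathbb T)^*=S$ and a $\Gm$-equivariant principal $\mathbb T$-bundle $\hat\cU\to\cU$. It carries a $\Gm\times\mathbb T$-invariant Poisson structure which induces $\epsilon\pi$ on $\cU$ and for which $\mathbb T$ has moment map $s$.
\end{itemize}
\end{prop}

\begin{proof}
Choose $D'\ge D$ such that $H^0(\End E(-D'))=0$ for all points of $\cN$. The group $G'=\mathrm{GL}_r(\cO_{D'})$ acts on $\tilde Z$ through $G$. Let $\hat\cN\subset T^*\hat{\mathcal B}$ be the open set on which $(E,\nabla)$ is stable.

Stable objects have only scalar automorphisms. So every point of $\hat\cN$ has the same one-dimensional stabilizer in $G'\times\Gm$. Therefore the moment map is a smooth map to the hyperplane $\Res\tr\xi=-\lambda d$. The variety $Z'\times_{\ft^*}S$ maps to this hyperplane by $(\xi,\epsilon\hbar)$. The fibre product of these two maps is smooth over $Z'\times_{\ft^*}S$, and it is a principal bundle over $\cU$. Now (i) follows from Proposition \ref{prop:local}(ii).

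Next form the Hamiltonian reduction of $\hat\cN\times\tilde Z$ by $G'$, with the opposite bracket on the second factor:
\[
\hat{\mathcal V}=\{\nabla|_{D'}=\xi\}/G'.
\]
As above it is smooth. It has a bracket of weight $-1$ with Casimir $\epsilon$. The scalars of $G'$ act through $\Gm\times T$. The quotient $\mathbb T$ of $\Gm\times T$ by their image acts freely on $\hat{\mathcal V}$, with moment map $(\lambda,\sigma)\in S$ for a suitable choice of signs. Put
\[
\hat\cU=\{(y,s)\in\hat{\mathcal V}\times S:\ (\lambda,\sigma)(y)=\epsilon(y)\,s\}.
\]
Then $\hat\cU/\mathbb T=\cU$. In particular $\hat\cU$ is smooth, and the open set $\epsilon\ne0$, where it agrees with $\hat{\mathcal V}$, is dense.

The functions on $\hat\cU$ are generated by those on $\hat{\mathcal V}$ and the linear coordinates $s_b$ of $S$. The $s_b$ commute, and $\epsilon\{s_b,\cdot\}$ is a generating vector field of $\mathbb T$. Hence $\epsilon\{\cdot,\cdot\}$ is regular on $\hat\cU$ and has moment map $s$. The $s_b$ commute with $\mathbb T$-invariant functions, so $\{\cdot,\cdot\}$ itself is regular on $\cU$. This defines $\pi$. Finally, $M_s$ is a reduction, by a free action, of an open subset of a product of twisted cotangent bundles of $\mathcal B$ and $J$. So it is symplectic.
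\end{proof}

\subsection{Properness}

Let $R\supset\CC$ be a discrete valuation ring with fraction field $F$ and valuation $v$. Let $\cO$ be the local ring of $C_R$ at the generic point of the special fibre. Fix a nonzero rational vector field $\partial$ on $C$; it preserves $\cO$. Let $\nabla$ be an $\hbar$-connection on a vector space over $F(C)$, with $\hbar\in R$.

We call a nonzero $\epsilon\in R$ \emph{bounding} if $\epsilon\nabla_\partial$ preserves an $\cO$-lattice. We call it \emph{sharp} if, in addition, either $\epsilon$ is a unit or $\epsilon\nabla_\partial$ is not nilpotent on the reduction of the lattice.

\begin{lem}\label{lem:sharp}
Sharpness does not depend on the lattice. After a finite extension of $F$ a sharp element exists. It has the least valuation among the bounding elements of all finite extensions.
\end{lem}

\begin{proof}
The reduction is nilpotent if and only if $(\epsilon\nabla_\partial)^k$ tends to zero $v$-adically. This does not depend on the lattice. It holds if there is a bounding $\epsilon'$ with $v(\epsilon')<v(\epsilon)$, which proves the last assertion.

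For existence, decompose the space into cyclic summands for $\nabla_\partial$. Let $u$ generate one of them, with relation $\nabla_\partial^ku=\sum_{j=1}^k c_j\nabla_\partial^{k-j}u$. Choose $\epsilon$ so that $v(\epsilon)$ is the maximum of $0$ and the numbers $-v(c_j)/j$, taken over all summands. In the basis $(\epsilon\nabla_\partial)^iu$ the operator $\epsilon\nabla_\partial$ has a companion matrix with integral entries $\epsilon^jc_j$. If $v(\epsilon)>0$, one of these entries is a unit. So $\epsilon$ is sharp.
\end{proof}

\begin{definition}\label{def:H}
For a divisorial valuation $v$ of $\CC(M_s)$ put $\bH(v)=v(\epsilon)$, where $\epsilon$ is sharp for the generic fibre of the universal connection.
\end{definition}

This is the logarithm of the spectral radius used in the theory of non-archimedean differential equations \cite{Ked}.

Let $\cU^\circ\subset\cU$ be the complement of the closed set where $\epsilon=0$ and the Higgs field $\nabla$ is nilpotent. Following Simpson \cite{Sim2}, put
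\[
\cW=[\cU^\circ/\Gm].
\]
It contains $\cM$ as the dense open set $\epsilon\ne0$. The bivector $\Pi=\epsilon\pi$ is $\Gm$-invariant, so it descends to $\cW$.

\begin{prop}\label{prop:W}
The stack $\cW$ is smooth and proper over $S$, with cyclic stabilizers of order at most $r$. Its coarse space $W$ is projective over $S$. Let $H$ be the $\QQ$-divisor on $W$ whose pull-back to $\cW$ is $\{\epsilon=0\}$. Then $r!H$ is Cartier and nef over $S$, and it is semiample on the fibre $W_0$. On each fibre, $v(H)=\bH(v)$ for all $v$.
\end{prop}

\begin{proof}
Where $\epsilon\hbar=0$, the characteristic polynomial of $\nabla$ has coefficients $b_j\in H^0((K_C(D))^{j})$ of weight $j\le r$. On $\cU^\circ$ they do not all vanish together with $\epsilon$. This gives the assertion on stabilizers, and shows that $r!H$ is Cartier.

Suppose that two $R$-points of $\cU^\circ$ differ over $F$ by a scalar $c\in F^\times$ with $v(c)>0$. Then the special fibre of one of them has $\epsilon=0$ and nilpotent Higgs field, as in the proof of Lemma \ref{lem:sharp}. This is excluded. By symmetry $c$ is a unit, so the action is proper and $\cW$ is separated.

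To prove properness, it is enough to extend an $F$-point of $\cM$ lying over an $R$-point of $S$. Choose a sharp $\epsilon$. A lattice preserved by $\epsilon\nabla_\partial$ extends $E$ to a vector bundle on $C_R$. On it $\epsilon\nabla$ is an $\epsilon\hbar$-connection with poles bounded by $D$, since this holds in codimension one. By (F1) we can make the special fibre stable. The point $\ell$ extends because $\bar J$ is projective. By sharpness we obtain an $R$-point of $\cU^\circ$. This also proves $v(H)=\bH(v)$.

On the boundary, and on $W_0$, the functions $\epsilon$ and $b_j$ define a morphism to a weighted projective space. The bundle $\cO(r!H)$ is the pull-back of the ample bundle $\cO(r!)$. So $H$ is effective and semiample on its support, hence nef over $S$.

For projectivity, compare \cite{dCZ}. Take a $\Gm$-linearized ample line bundle on $\cU^\circ$ and finitely many sections $a_i$ which are weight vectors and whose nonvanishing loci form an affine cover. Replace the bundle and the sections by their $r!$-th powers, and let $k$ be a large multiple of $r!$. Multiply each $a_i$ by a positive power of $\epsilon$, or on the boundary by a positive power of a coordinate of some $b_j$, so as to reach weight $k$. The products are sections of one line bundle on $W$, or of its restriction to the boundary. Their nonvanishing loci are affine, and they cover $\cM$ and the boundary respectively. So on every closed subvariety of positive dimension in a fibre, this line bundle has a nonzero section which vanishes somewhere. It is ample over $S$ by the Nakai--Moishezon criterion for algebraic spaces \cite[Theorem 3.11]{Kol}.
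\end{proof}

Since $S$ is simply connected, each component of $\cW$ has nonempty connected fibres. From now on we keep only the component that contains $M$.

\subsection{Proof of Theorem \ref{thm:A}}

The first assertion follows from Propositions \ref{prop:U} and \ref{prop:W}, applied to the fibre $\cW_s$ with $s=(1,\rho)$. To pass from the stack to varieties we use the following lemma. Its proof depends on the factor $\epsilon$ in $\Pi=\epsilon\pi$.

\begin{lem}\label{lem:ext}
Let $\Gamma$ be a prime divisor on or over $W$, with centre in the boundary and with discrepancy $a(\Gamma,W)\le0$. At the generic point of $\Gamma$, the bivector $\Pi$ is a regular section of $\bigwedge^2T(-\log\Gamma)$, and every vector field which is regular on $\cW$ near the centre is regular. The same holds for each fibre $W_s$.
\end{lem}

\begin{proof}
\'Etale locally $W$ is the quotient of a smooth chart $U$ of $\cW$ by a finite group. Let $\Gamma'$ be a divisor over $U$ lying over $\Gamma$, and let $v$ be its valuation, normalized to extend $\mathrm{ord}_\Gamma$. The module $\Omega_{\log}$ of logarithmic $1$-forms at the generic point of $\Gamma'$ is pulled back from the one at $\Gamma$. So a rational tensor on $W$ has integral order with respect to a basis of $\Omega_{\log}$.

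Let $c_1,c_2,\ldots\ge0$ be the valuations of the elementary divisors of $\Omega_U\otimes\cO_{\Gamma'}\subset\Omega_{\log}$. Their sum is the log discrepancy of $v$ over $U$. By the ramification formula \cite[Proposition 5.20]{KM},
\[
\sum c_i\le a(\Gamma,W)+1\le1 .
\]
Hence a regular bivector on $U$ has logarithmic order at least $-1$. On $U$ the bivector $\Pi$ is $\epsilon$ times a regular bivector, and $v(\epsilon)>0$. So the order of $\Pi$ is an integer greater than $-1$.

The assertion on vector fields is clear if $\Gamma$ is a divisor on $W$. Otherwise at least two $c_i$ are positive, because the number of positive $c_i$ is the codimension of the centre. Then all $c_i<1$, so the order of a regular vector field is again an integer greater than $-1$.
\end{proof}

Now let $r=2$. Locally $\cW_s$ is the quotient of a smooth chart by a subgroup of $\{\pm1\}$. We can choose coordinates in which the action is diagonal and the boundary is a union of coordinate hyperplanes. The locus with nontrivial stabilizer is then a coordinate subspace contained in the boundary. Blow it up. The involution becomes a reflection in the exceptional divisor $y=0$. So the coarse space is a smooth projective variety with simple normal crossing boundary.

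Regular vector fields of the chart lie in $y^{-1}T(-\log y)$, and $y$ divides $\epsilon$. So the logarithmic order of $\Pi$ in $y$ is at least $-1$. It is even, because $\Pi$ is invariant, hence it is nonnegative. Lemma \ref{lem:ext} covers the other boundary components. Thus $\Pi$ is a logarithmic bivector along every boundary component $\Gamma$. It follows that $\Pi^n$, as a section of the anticanonical bundle, vanishes along $\Gamma$. This proves Theorem \ref{thm:A}.\qed

\section{Minimal compactifications}\label{sec:min}

\subsection{Uniqueness and B\"acklund maps}

\begin{lem}\label{lem:neg}
Let $X$ be a minimal compactification. Let $X'$ be a projective terminal variety birational to $X$, with a $\QQ$-Cartier divisor $H'$ such that $v(H')=v(H)$ for all $v$. Then every prime divisor of $X$ is a divisor on $X'$.
\end{lem}

\begin{proof}
Take a common resolution with maps $p$ to $X$ and $q$ to $X'$, and write its canonical divisor as $p^*K_X+F=q^*K_{X'}+F'$. By terminality, $F$ and $F'$ are effective and contain all exceptional divisors of $p$ and $q$ respectively. As $p^*H=q^*H'$, we have
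\[
F'-F=p^*(K_X+NH)-q^*(K_{X'}+NH'),
\]
which is $q$-nef. Also $q_*(F-F')\ge0$. The negativity lemma gives $F\ge F'$. So every $q$-exceptional divisor is $p$-exceptional.
\end{proof}

\begin{definition}\label{def:Back}
A \emph{B\"acklund map} is a birational map $M\dashrightarrow M'$ between two of our moduli spaces under which the generic connections, regarded over the field $\CC(M\times C)$, are related by a sequence of the following operations: isomorphism, twist by a rank one connection defined over $\CC$, duality, an automorphism of $C$, and, for $C=\PP^1$, an invertible middle convolution \cite{Kat,Ari}.
\end{definition}

\begin{lem}\label{lem:Back}
B\"acklund maps preserve $\bH$.
\end{lem}

\begin{proof}
The inverse of each operation is an operation of the same kind. So it is enough to show that a bounding $\epsilon$ stays bounding. This is clear except for the middle convolution with parameter $\gamma\notin\mathbb Z$.

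Let $D'$ be a divisor which contains $\infty$ and bounds the poles. The middle convolution is a subquotient of the Gauss--Manin connection, in the variable $x$, on $H^1_{\rm dR}$ of $\nabla'=\nabla+\gamma\,dz/(z-x)$ over $\PP^1\setminus(D'\cup\{x\})$. Extend $\epsilon\nabla$ to a bundle $\mathcal E$ on $\PP^1_R$, and let $\cO$ be the ring defined before Lemma \ref{lem:sharp}, in the variable $x$. Since $\gamma\notin\mathbb Z$, for $k\gg0$ the image of $H^0(\PP^1_\cO,\mathcal E\otimes\Omega^1(kD'+[x]))$ is a lattice in $H^1_{\rm dR}$. Differentiating a representative in $x$ creates at most a double pole at $z=x$. This pole is removed by subtracting $\nabla'u$ with $u\in H^0(\PP^1_\cO,\mathcal E((k-1)D'+[x]))$. As $\epsilon\nabla'u$ is integral, the lattice is preserved by $\epsilon\partial_x$. Invariant lattices pass to subquotients.
\end{proof}

Lemmas \ref{lem:neg} and \ref{lem:Back} prove Theorem \ref{thm:B}(iv).

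\subsection{The boundary}

We prove parts (ii), (iii) and (v). Let $X$ be a minimal compactification of $M=M_s$. The divisors $H$ on $X$ and on $W_s$ have the same pull-back to a common resolution. So $H$ is effective and nef on $X$. A valuation has $\bH(v)=0$ exactly when it has a centre in $M$. Hence $\Supp H=X\setminus M$.

Resolve $W_s$ and run the minimal model program over $W_s$ \cite{BCHM}. This gives a terminal variety $X'\to W_s$ with $K_{X'}$ nef over $W_s$. By the negativity lemma, all divisors of $X'$ have discrepancy $\le0$ over $W_s$. By Lemma \ref{lem:neg}, so do all divisors of $X$. Lemma \ref{lem:ext} now shows that $\omega^{-1}$ is a logarithmic bivector at the generic point of each boundary component $Y_i$. Since $X$ is normal, it defines a bracket on $\cO_X$. Its $n$-th power vanishes along each $Y_i$. This proves (ii).

\begin{lem}
The numerical dimension of $H$ on $W_s$ is $n$.
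\end{lem}

\begin{proof}
Intersection numbers are constant in the family $W\to S$, so we may take $s=0$. We must then show that the proper Hitchin map $b=(b_j)$ on $M_0$ has an image of dimension $n$. The components of $b$ Poisson commute on $T^*\mathcal B$ \cite{Mar}, hence on its reduction $M_0$. So the image has dimension at most $n$.

Let $P'\subset G'$ be the preimage of $P$. Then $M_0$ is the reduction of the stable part of $T^*\mathcal B$ by $P'$ at $\chi$. On the level set, the Liouville form $\vartheta$ is $P'$-invariant and takes the value $\chi(x)$ on the vector field of $x\in\mathrm{Lie}\,P'$. Recall that $\chi$ integrates to a homomorphism to $\mathbb G_a$. The associated $\mathbb G_a$-bundle on $M_0$ has a $C^\infty$ section. This gives a $C^\infty$ function $f$ on the level set with $x\cdot f=\chi(x)$. Then $\vartheta-df$ descends to a primitive of $\omega$.

An exact holomorphic form on a smooth projective variety is zero. So the general fibres of $b$ are isotropic, and the image has dimension at least $n$.
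\end{proof}

Write $H=\sum h_iY_i$ on $X$, with all $h_i>0$. The lemma gives $H^{n+1}\cdot A^{n-1}=0$, and hence $Y_i\cdot H^n\cdot A^{n-1}=0$ for all $i$. Therefore
\[
K_X\cdot Y_i\cdot H^{n-1}\cdot A^{n-1}=(K_X+NH)\cdot Y_i\cdot H^{n-1}\cdot A^{n-1}\ge0 .
\]
The sum of these numbers with weights $h_i$ is $-Y\cdot H^n\cdot A^{n-1}=0$. So they all vanish, which proves (iii).

If $n=1$, then $X$ is smooth, and (ii) and (iii) are the conditions \eqref{eq:OP}. Let $X'$ underlie another Okamoto--Painlev\'e pair with open part $M$. The exceptional curves of a common resolution can be taken to lie over the two boundaries, on which $K_X$ and $K_{X'}$ are numerically trivial. So the proof of Lemma \ref{lem:neg} applies with $N=0$ in both directions. It gives $X\cong X'$, which proves (v).

\subsection{The minimal model program in the family}

It remains to prove (i). Resolve $W$ and run the minimal model program over $W$. We obtain a $\QQ$-factorial terminal variety $\cX^0\to W$, isomorphic to $W$ over $\cM$, all of whose divisors have discrepancy $\le0$ over $W$. The canonical bundle of $\cM$ is trivial, so $K_{\cX^0}\sim-\mathcal Y$ for a divisor $\mathcal Y$ supported on the boundary. Fix $N>2\,r!\dim\cX^0$ with $NH\ge\mathcal Y$, and put $K_N=K+NH$. We use the same letter for a divisor and its transforms.

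Choose $A$ ample over $S$ with $K_N+A$ nef over $S$. Run the $K_N$-minimal model program over $S$ with scaling of $A$ \cite{BCHM}:
\[
\cX^0\dashrightarrow\cX^1\dashrightarrow\cX^2\dashrightarrow\cdots .
\]
This is possible because, for each rational $\beta>0$, the ample divisor $NH+\beta A$ is $\QQ$-linearly equivalent to a klt boundary.

Suppose that $r!H$ is Cartier and nef over $S$ on $\cX^i$. A $K_N$-negative extremal ray is then $K$-negative. It contains a curve $\Sigma$ with $-K\cdot\Sigma\le2\dim\cX^i$ \cite{Kaw}, and the choice of $N$ forces $H\cdot\Sigma=0$. So $r!H$ descends to a Cartier divisor under the contraction, and it is Cartier and nef over $S$ on $\cX^{i+1}$. Moreover $K_N\sim NH-\mathcal Y\ge0$, so the contraction is birational and its exceptional locus lies in the boundary. It follows that every $\cX^i$ is $\QQ$-factorial and terminal, that $\cX^i\setminus\Supp H=\cM$, and that the divisors $H$ on all $\cX^i$ have the same pull-back to a common resolution.

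The bundle $\hat\cU$ makes $W\to S$ a twistor deformation in the sense of Kaledin \cite{Kal}. For symplectic varieties such deformations are known to be locally trivial \cite{Nam}. We show that local triviality extends to $K$-negative contractions. The reason is that the canonical divisor is supported on divisors along which $\Pi$ is logarithmic.

\begin{prop}\label{prop:twistor}
Let $f\colon\cX^i\to\mathcal Z$ be the identity or the contraction in the $i$-th step. Analytically locally on $\mathcal Z$, the morphism $f$ is the product of its restriction to a fibre with an open subset of $S$. If $f$ is small, the same holds for its flip.
\end{prop}

\begin{proof}
Let $\psi\in S$ be a sufficiently divisible character of $\mathbb T$, so that the line bundle which it defines through $\hat\cU$ descends to $W$. Choose a rational section $u$, with divisor $L$, and regard it as a $\Gm$-invariant rational function on $\hat\cU$. Let $\{\cdot,\cdot\}$ now denote the bracket of Proposition \ref{prop:U}(iii), which induces $\Pi$. Then
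\[
\zeta=\{\log u,\cdot\}
\]
is a rational vector field on $W$. Since $s$ is the moment map, $\zeta$ lifts the constant vector field $\pm\psi$ on $S$. If $g$ is a local equation of $L$, then $u/g$ is invertible, so $\zeta-\{\log g,\cdot\}$ is regular on the corresponding open substack of $\cW$.

Every boundary divisor $\Gamma$ of $\cX^i$ is a divisor of $\cX^0$, so Lemma \ref{lem:ext} applies to it. Hence $\{\log g,\cdot\}$ is regular at the generic point of $\Gamma$ for \emph{every} nonzero rational function $g$. By the second part of that lemma, $\zeta$ is regular there too.

Let $L$ also denote the closure of $L\cap\cM$ in $\cX^i$. If $f$ contracts a ray, then $\mathcal Y\sim-K$ is positive on it. So there is $c\in\QQ$ such that $L+c\mathcal Y$ is trivial on the ray. By the contraction theorem, every point of $\mathcal Z$ has a neighbourhood $U$ such that
\[
k(L+c\mathcal Y)=\mathrm{div}(g)\quad\text{on }f^{-1}(U)
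\]
for some integer $k>0$ and some rational function $g$. If $f$ is the identity, the same holds with $c=0$, by $\QQ$-factoriality. The vector field $\zeta-\frac1k\{\log g,\cdot\}$ is regular on $\cM\cap f^{-1}(U)$ and at the generic points of the boundary. By normality it is regular on $f^{-1}(U)$. It still lifts $\pm\psi$, because the functions on $S$ are Casimirs of $\Pi$.

Such characters $\psi$ span $S$. The vector fields that we have found descend to $U$, since $f_*\cO=\cO$. They are also regular on the flip over $U$, since the flip is small. Vector fields on reduced complex spaces have local flows \cite{Kau}. As $f$ and its flip are proper, these flows are defined near an entire fibre of $f$ or of the flip. Composing the flows for a basis of $S$ gives the product decomposition.
\end{proof}

In particular, every fibre $X^i_s$ of $\cX^i\to S$ is a normal terminal variety, and its canonical divisor is the restriction of $K_{\cX^i}$. Each step restricts to a birational contraction $X^i_s\dashrightarrow X^{i+1}_s$. The exceptional locus of $f$ maps openly and properly to $S$. Therefore
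\begin{equation}\label{eq:horizontal}
\text{every step contracts a $K_N$-negative curve in the fibre over }0\in S .
\end{equation}

\subsection{Proof of Theorem \ref{thm:B}(i)}

We prove termination by comparison with the fibre over $0$, in the manner of \cite[Section 3]{HMX}. We use the following results for $\QQ$-factorial klt pairs.
\begin{itemize}
\item A minimal model program with scaling terminates if the boundary is big \cite[Corollary 1.4.2]{BCHM}. So, in an infinite program with scaling of a big divisor, the scaling numbers are positive and tend to zero.
\item There is no infinite program with such scaling numbers if the pair has a minimal model \cite[Theorem 4.1(iii)]{Bir}.
\item A pair which is projective over a normal variety $B$, and has a good minimal model over a dense open subset of $B$, has a good minimal model over $B$ \cite[Theorem 1.1]{HX}.
\end{itemize}

Let $X'$ be a small $\QQ$-factorialization of $X^0_0$. The semiample divisor $r!H$ defines the Stein factorization $X'\to B$ of the compactified Hitchin map. Over the open set $\epsilon\ne0$ we have $X'=M_0$, whose canonical bundle is trivial. So $X'$ has a minimal model over $B$. On it $K_N$ is nef, because any $K_N$-negative extremal ray would be $H$-trivial, as above, and so would be contracted to a point of $B$. Since $NH$ is $\QQ$-linearly equivalent to a klt boundary, the $K_N$-program on $X'$ with scaling of $A$ terminates. Let $X^*$ be its result. There is $\beta_*>0$ such that, for all $\beta\in[0,\beta_*]$, the divisor $K_N+\beta A$ is nef on $X^*$ and the map $X'\dashrightarrow X^*$ is $(K_N+\beta A)$-nonpositive.

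Suppose that the program for $\cX^0$ is infinite, with scaling numbers $\beta_i\to0$. Choose $i$ with $\beta_i<\beta_{i-1}<\beta_*$, and let $\beta\in[\beta_i,\beta_{i-1}]$. Then $K_N+\beta A$ is nef on $X^i_0$. It is nonpositive on the curves contracted in all earlier steps. So the birational contraction $X'\dashrightarrow X^i_0$ is $(K_N+\beta A)$-nonpositive. By the negativity lemma, the pull-backs of $K_N+\beta A$ from $X^i_0$ and from $X^*$ to a common resolution coincide. This holds for two values of $\beta$, so the pull-backs of $K_N$ coincide. Hence $K_N$ is nef on $X^i_0$, which contradicts \eqref{eq:horizontal}.

So the program ends with a variety $\cX$ on which $K_N$ is nef over $S$. By Proposition \ref{prop:twistor}, the family $\cX\to S$ is locally a product, and each fibre is a minimal compactification of $M_s$. This completes the proof of Theorem \ref{thm:B}.\qed

\section{Degree growth of Schlesinger transformations}\label{sec:deg}

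\subsection{Schlesinger transformations}

Let $\eta$ be the generic point of the hyperplane $\hbar=1$ in $S$. Let $M_\eta\subset X_\eta$ be the fibres of $\cM\subset\cX$ over $\eta$. If the moduli space is disconnected, we take all its components here. Fix integers $\mu_a$ with $\sum r_a\mu_a=0$.

The exponents at $\eta$ are nonresonant. So each $\hat E_\alpha$ is uniquely a direct sum of $\nabla$-invariant $\CC[[w_\alpha]]$-submodules $\hat E_a$ with scalar residues. The \emph{Schlesinger transformation} $\tau$ replaces $\hat E_a$ by $w_\alpha^{\mu_a}\hat E_a$. It preserves $d$ and sends $\rho$ to $\rho+\mu$.

It also preserves stability, because all connections over $\eta$ are irreducible. Indeed, a subconnection of degree $d'$ with multiplicities $r'_a$ satisfies $d'+\sum r'_a\rho_a=0$. At $\eta$ this forces $(d',r'_a)$ to be proportional to $(d,r_a)$, which coprimality excludes for a nonzero proper subconnection.

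Thus $\tau$ is an automorphism of the scheme $M_\eta$ lying over the translation by $\mu$. Theorem \ref{thm:B}(iv), applied to very general closed fibres, shows that it is an isomorphism in codimension one on $X_\eta$. So it acts on the divisor class group, and $(\tau^j)^*=(\tau^*)^j$. For an ample divisor $A$ on $X_\eta$ we put
\[
\deg\tau^j=(\tau^j)^*A\cdot A^{2n-1}.
\]

\subsection{Proof of Corollary \ref{cor:C}}

Let $\mathcal E$ be the universal bundle on $M_\eta\times C$. Put $\mathcal F_a=\hat{\mathcal E}_a/w_\alpha\hat{\mathcal E}_a$, a vector bundle on $M_\eta\times\{t_i\}$. Up to a line bundle from $M_\eta$, the pull-back of $\mathcal E$ by $\tau^j$ is the modification of $\mathcal E$ described above. In the Grothendieck group this modification has class
\[
[\mathcal E]-j\sum_a\mu_a[\mathcal F_a].
\]
The determinant line bundle $\Theta$ of (F1) depends additively on this class. So $(\tau^*-1)^2\Theta=0$ in $\mathrm{Pic}(M_\eta)$.

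Extend $\Theta$ to a divisor class $\bar\Theta$ on $X_\eta$. Then $(\tau^*-1)^2\bar\Theta$ is a combination of boundary components. These are finite in number and are permuted by $\tau^*$. So the second differences of the sequence $(\tau^*)^j\bar\Theta\cdot A^{2n-1}$ are bounded, and the sequence is $O(j^2)$.

By Lemma \ref{lem:nf}(b) and nonresonance, a connection over $\eta$ determines its parabolic structure. So $M_\eta\to\cN\times\eta$ is quasi-finite, and $\Theta$ is ample on $M_\eta$. For large $k$, the class $k\bar\Theta-A$ is therefore the sum of an effective divisor and a combination of boundary components. As $\tau^*$ preserves effective divisors, we conclude that
\[
\deg\tau^j\le k\,(\tau^*)^j\bar\Theta\cdot A^{2n-1}+O(1)=O(j^2).\qed
\]

\end{document}
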